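\documentclass[reqno,oneside,12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\norm}[1]{\|#1\|}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
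\numberwithin{equation}{section}

\begin{document}

\title[Strict comparison without almost finiteness]{Strict comparison for $C^*$-algebras of ample groupoids without almost finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a minimal principal ample groupoid with infinite compact unit space. We prove that if $C_r^*(G)$ is exact, then it has real rank zero, and it is either purely infinite or has stable rank one and strict comparison. Neither amenability nor dynamical comparison is assumed, so the result applies to every free minimal action of an exact group on the Cantor set. The theorem also allows twists, isotropy of measure zero, and a failure of exactness on small sets. In this form it contains the theorem of Ara, B\"onicke, Bosa and Li on almost finite groupoids.
\end{abstract}

\maketitle

Phillips \cite{Phi} proved that crossed products of free minimal $\mathbb Z^d$-actions on the Cantor set have stable rank one, real rank zero and comparison of projections. His method was to locate a large AF subgroupoid. Matui's almost finiteness \cite{Mat} supplies such subgroupoids locally. For a minimal almost finite ample groupoid $G$, Suzuki \cite{Suz} showed that $C_r^*(G)$ has stable rank one. Ara, B\"onicke, Bosa and Li \cite{ABBL} showed that it has strict comparison and real rank zero and that, in the separable non-elementary case, its Cuntz semigroup is unchanged by tensoring with the Jiang--Su algebra $\Z$.

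Much has been added since. Ma and Wu \cite{MW} proved tracial $\Z$-stability for minimal almost elementary groupoids, a class which includes the minimal almost finite ones. Glasner and Liu \cite{GL} established dynamical comparison for all zero-dimensional actions of countably infinite amenable groups. Building on their method, Elek and Tim\'ar \cite{ET} showed that a second countable minimal principal amenable groupoid over the Cantor set is almost finite or purely infinite, and Liu, Ma and Wu \cite{LMW} obtained dynamical comparison for $\sigma$-compact minimal ample groupoids which are amenable or fiberwise supramenable.

Two kinds of examples lie outside the scope of these theorems. The first consists of free actions of non-amenable groups which preserve a probability measure. Here Bell, Geffen and Kerr \cite{BGK} obtained stable rank one for generic actions in certain spaces of actions of free products. Bell \cite{Bel} obtained selflessness, and with it strict comparison and real rank zero, for certain classes of crossed products with a unique trace. The second kind consists of actions without dynamical comparison, which exist by work of Boldrini and Prasad \cite{BP}.

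The purpose of this paper is to show that exactness can take the place of both finite approximation and dynamical comparison. We call a groupoid \emph{almost exact} if each of its compact subsets lies, away from a dynamically small set of units, in an open subgroupoid with exact $C^*$-algebra (Definition~\ref{def:almost exact}). This holds whenever $C_r^*(G)$ is exact, and also whenever $G$ is minimal and almost finite. We call $G$ \emph{essentially free} if its non-trivial isotropy is null for every invariant probability measure. Principal groupoids are effective and essentially free.

\begin{thmx}\label{thmA}
Let $G$ be a minimal, effective, essentially free, almost exact ample groupoid with infinite compact unit space. Let $\Sigma$ be a twist over $G$ and put $A=C_r^*(G,\Sigma)$. Then $A$ is simple and has real rank zero, and $\Cu(A)$ is almost unperforated and almost divisible. Moreover:
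\begin{enumerate}
\item if $G$ has an invariant probability measure, then $A$ has strict comparison with respect to tracial states and stable rank one;
\item if $G$ has no invariant probability measure, then $A$ is purely infinite.
\end{enumerate}
If $G$ is second countable, then $a\mapsto a\otimes 1$ induces an isomorphism $\Cu(A)\cong\Cu(A\otimes\Z)$.
\end{thmx}

A minimal almost finite groupoid either satisfies these hypotheses or has a matrix algebra as its $C^*$-algebra (Proposition~\ref{prop:almost finite}). So Theorem~\ref{thmA} contains the main theorem of \cite{ABBL}, including its non-separable and non-exact cases. For group actions it gives the following.

\begin{corx}\label{corB}
Let an exact discrete group $\Gamma$ act minimally on the Cantor set $X$.
\begin{enumerate}
\item If there is an invariant probability measure, and the action is essentially free for every such measure, then $C(X)\rtimes_r\Gamma$ has strict comparison, real rank zero and stable rank one.
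\item If there is no invariant probability measure and the action is topologically free, then $C(X)\rtimes_r\Gamma$ is purely infinite.
\end{enumerate}
\end{corx}

Part (1) involves no genericity and no restriction on the simplex of invariant measures. Part (2) yields the dichotomy between stable finiteness and pure infiniteness without the almost unperforation of the type semigroup that R{\o}rdam and Sierakowski \cite{RS} assume. It applies in particular to the actions without invariant measures in \cite{BP}, for which dynamical comparison fails. Since twists are allowed, there is also a formulation that does not mention groupoids.

\begin{corx}\label{corC}
Let $A$ be a separable unital simple exact $C^*$-algebra which has a $C^*$-diagonal with Cantor spectrum. Then $A$ has real rank zero, and it is either purely infinite or has stable rank one and strict comparison.
\end{corx}

The proof has two independent halves. Theorem~\ref{thm:diagonal} compares projections of $C(G^{(0)})$ inside $A$, by means of partial isometries that need not come from bisections. Theorem~\ref{thm:RI} says that a positive contraction $b\in A$ is invertible on a clopen set whose measure is at least the trace of $b$, up to a small error. This reduces the comparison of positive elements to that of clopen sets. In both halves, exactness serves only to test positivity on vectors with boundedly many non-zero coordinates. The idea of discarding a small set in order to work in a better subgroupoid is taken from \cite{Phi,Suz,ABBL}; other sources are credited where they are used. Stable rank one and real rank zero are deduced at the end, with the help of theorems of Lin \cite{Lin} and of Coward, Elliott and Ivanescu \cite{CEI}.

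\medskip
\textbf{In what follows $G$ is a Hausdorff ample groupoid with compact unit space $X=G^{(0)}$, $\Sigma$ is a twist over $G$, and $A=C_r^*(G,\Sigma)$. No countability assumption is made unless stated.}

\section{Preliminaries}

This section fixes notation, states the general results that we quote, and introduces almost exactness.

\subsection{The Cuntz semigroup}
Let $B$ be a $C^*$-algebra and $a,b\in(B\otimes\K)_+$. We write $a\precsim b$ if $a$ is a limit of elements $vbv^*$, and $\langle a\rangle$ for the class of $a$ in the Cuntz semigroup $\Cu(B)$. On projections, $\precsim$ is Murray--von Neumann subequivalence. We use two standard facts freely: $\norm{a-b}<\eps$ implies $(a-\eps)_+\precsim b$, and $a\precsim b$ holds exactly when for every $\eps>0$ there is $\delta>0$ with $(a-\eps)_+\precsim(b-\delta)_+$.

The semigroup $\Cu(B)$ is \emph{almost unperforated} if $(k+1)x\le ky$ implies $x\le y$. It is \emph{almost divisible} if for all $a\in(B\otimes\K)_+$, $\eps>0$ and $k\in\N$ there is $y\in\Cu(B)$ with $ky\le\langle a\rangle$ and $\langle(a-\eps)_+\rangle\le(k+1)y$. If both conditions hold, $B$ is called \emph{pure}.

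\begin{thm}\label{thm:quoted}
Let $B$ be a unital simple infinite-dimensional $C^*$-algebra.
\begin{enumerate}
\item \textup{\cite[Corollary~1.3]{Lin}} If $B$ is stably finite and pure, then it has stable rank one.
\item \textup{\cite[Corollary~5]{CEI}} If $B$ has stable rank one and every element of $\Cu(B)$ is the supremum of an increasing sequence of classes of projections, then $B$ has real rank zero.
\item \textup{\cite[Corollary~8.12]{Thi}} If $B$ is separable, has stable rank one, and $\Cu(B)$ is almost unperforated, then $b\mapsto b\otimes1$ induces an isomorphism $\Cu(B)\cong\Cu(B\otimes\Z)$.
\end{enumerate}
\end{thm}

Lin states (1) for separable algebras, and the general case follows by the usual exhaustion. Given $b\in B$, choose separable simple unital infinite-dimensional subalgebras $b\in B_1\subseteq B_2\subseteq\cdots$ (see \cite[II.8.5]{Bla}) and increasing countable dense sets $D_n\subseteq(B_n\otimes\K)_+$, closed under $c\mapsto(c-\eps)_+$ for rational $\eps$. Arrange that every subequivalence between members of $D_n$ which holds over $B$ holds over $B_{n+1}$, and that $D_{n+1}$ contains witnesses of almost divisibility for all $a\in D_n$, all rational $\eps$ and all $k$. Then $B'=\overline{\bigcup_nB_n}$ is simple, $\Cu(B')\to\Cu(B)$ is an order embedding, and $B'$ is pure. So $b$ is a limit of invertible elements of $B'$.

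\subsection{Strict comparison}
A tracial state $\tau$ on $B$ is extended to $(B\otimes\K)_+$ as $\tau\otimes\Tr$, and we put $d_\tau(a)=\lim_n\tau(a^{1/n})$. This quantity is monotone for $\precsim$ and lower semicontinuous in $\tau$. The numbers $d_\tau((a-\eps)_+)$ are finite and increase to $d_\tau(a)$ as $\eps\to0$. A unital simple $C^*$-algebra with a tracial state has \emph{strict comparison} if $a\precsim b$ whenever $d_\tau(a)<d_\tau(b)$ for all tracial states $\tau$. In that case $\Cu(B)$ is almost unperforated: if $(k+1)\langle a\rangle\le k\langle b\rangle$ and $b\neq0$, then $d_\tau((a-\eps)_+)<d_\tau(b)$ for all $\tau$ and all $\eps>0$.

\subsection{Groupoids}
We refer to \cite{Sim} for \'etale groupoids and twists. We write $G_x=s^{-1}(x)$ and $\Iso(G)=\{g:r(g)=s(g)\}$. The set $M(G)$ of invariant regular Borel probability measures on $X$ is weak$^*$-compact, and may be empty. The groupoid is \emph{effective} if the interior of $\Iso(G)$ is $X$. It is \emph{essentially free} if $\mu(s(C))=0$ for all $\mu\in M(G)$ and all compact $C\subseteq\Iso(G)\setminus X$. If $G$ is minimal, then invariant measures have full support. Hence a minimal essentially free groupoid with $M(G)\neq\emptyset$ is effective.

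Elements of $C_c(G,\Sigma)$ are sections of the line bundle associated with $\Sigma$. Over a compact open subset of $G$ this bundle has a continuous section of modulus one, because the base is compact and totally disconnected. Let $E:A\to C(X)$ be the canonical faithful expectation. After a choice of unit vectors in the fibres of the bundle, the regular representation $\lambda_x$ acts on $\ell^2(G_x)$, and
\[
\abs{\langle\lambda_x(a)e_\gamma,e_{\gamma'}\rangle}=\abs{a(\gamma'\gamma^{-1})},\qquad
\langle\lambda_x(a)e_\gamma,e_\gamma\rangle=E(a)(r(\gamma)).
\]
The direct sum of the $\lambda_x$ is faithful. Each $\mu\in M(G)$ gives a tracial state $\tau_\mu(a)=\int E(a)\,d\mu$, and we abbreviate $d_{\tau_\mu}$ to $d_\mu$.

For clopen $W,V\subseteq X$ we write $W\precsim V$ if some compact open bisection has source $W$ and range inside $V$. A section of modulus one over that bisection shows that $1_W\precsim1_V$ in $A$. The next lemma is standard.

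\begin{lem}\label{lem:minimal}
Suppose that $G$ is minimal and $X$ is infinite. Let $V\subseteq X$ be non-empty and clopen, and let $m\in\N$.
\begin{enumerate}
\item There are $m$ compact open bisections with a common non-empty source $V'$ and with pairwise disjoint ranges inside $V$. In particular $\mu(V')\le1/m$ for all $\mu\in M(G)$.
\item There is a clopen $Y\subseteq V$ with $m\mu(Y)\le\mu(V)\le(m+1)\mu(Y)$ for all $\mu\in M(G)$.
\item If $G$ is effective, then for every non-zero $b\in A_+$ there is a non-empty clopen $U\subseteq X$ with $1_U\precsim b$. In particular $A$ is simple.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The space $X$ has no isolated points, so every orbit meets $V$ in an infinite set. Take $m$ arrows with a common source and distinct ranges in $V$, and small bisections around them.

(2) Apply (1) with $m^2$ in place of $m$. By minimality and compactness we can add further compact open bisections so that $V=\bigsqcup_ir(B_i)$, where $s(B_i)\subseteq V'$ and each point of $V'$ lies in at least $m^2$ of the sets $s(B_i)$. Partition $V'$ into clopen sets $P$, each contained in or disjoint from every $s(B_i)$. If $P$ is contained in $h$ of them, put $\lfloor h/m\rfloor$ of the corresponding sets $r(B_iP)$ into $Y$. As $h\ge m^2$, we have $m\lfloor h/m\rfloor\le h\le(m+1)\lfloor h/m\rfloor$.

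(3) Assume $\norm{E(b)}=1$ and take a self-adjoint $c\in C_c(G,\Sigma)$ with $\norm{b-c}<1/4$. By effectiveness, $s((\supp c\cap\Iso(G))\setminus X)$ is closed and nowhere dense. So there is a non-empty clopen $U$ on which $E(b)>3/4$ and for which $U(\supp c)U\subseteq X$. Then $1_Uc1_U=E(c)1_U\ge\frac12 1_U$, whence $1_Ub1_U\ge\frac14 1_U$. Finally, $1_U$ is full in $A$ by minimality.
\end{proof}

\subsection{Almost exactness}
We call a groupoid $H$ \emph{exact} if $C_r^*(H,\Sigma')$ is an exact $C^*$-algebra for at least one twist $\Sigma'$ over $H$, for instance the trivial one. Amenable groupoids and transformation groupoids of exact groups are exact; see \cite{BO}.

\begin{defi}\label{def:almost exact}
The groupoid $G$ is \emph{almost exact} if for every compact $C\subseteq G$ and every non-empty clopen $V\subseteq X$ there are an exact open subgroupoid $H\supseteq X$ and a clopen set $W\precsim V$ such that
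\[
r(C\setminus H)\cup s(C\setminus H)\subseteq W.
\]
\end{defi}

Exact groupoids are almost exact, with $H=G$ and $W=\emptyset$. Recall from \cite{Mat} that $G$ is \emph{almost finite} if for every compact $C\subseteq G$ and $\eps>0$ there is a compact open principal subgroupoid $H\supseteq X$ with $\abs{CHx\setminus Hx}<\eps\abs{Hx}$ for all $x\in X$.

\begin{prop}\label{prop:almost finite}
A minimal almost finite groupoid $G$ has an invariant probability measure and is effective, essentially free and almost exact. If $X$ is finite, then $C_r^*(G)$ is a matrix algebra.
\end{prop}

\begin{proof}
We use three known facts about such $G$; see \cite[Section~1.4 and Lemma~2.3]{ABBL}. First, $M(G)\ne\emptyset$. Second, clopen sets with $\mu(W)<\mu(V)$ for all $\mu\in M(G)$ satisfy $W\precsim V$. Third, for compact $C\subseteq G$ and $\eps>0$ there are a compact open principal subgroupoid $H\supseteq X$ and a clopen $W\supseteq r(C\setminus H)\cup s(C\setminus H)$ with $\mu(W)<\eps$ for all $\mu\in M(G)$.

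Such an $H$ is amenable, hence exact. Taking $\eps=\min_\mu\mu(V)>0$ gives almost exactness. If $C\subseteq\Iso(G)\setminus X$, then $C\cap H=\emptyset$, so $\mu(s(C))<\eps$ for every $\eps>0$. Thus $G$ is essentially free, and therefore effective. A minimal effective groupoid over a finite set is the full equivalence relation on that set.
\end{proof}

\begin{rem}\label{rem:amplify}
Let $\mathcal R_n$ be the full equivalence relation on $\{1,\dots,n\}$. Then $M_n(A)$ is a twisted $C^*$-algebra of $G\times\mathcal R_n$, whose invariant probability measures are the products of those of $G$ with the uniform measure. The hypotheses of Theorem~\ref{thmA} pass to $G\times\mathcal R_n$. Only almost exactness needs comment. Given $C\times\mathcal R_n$ and $V\times\{i\}$, take $V'$ from Lemma~\ref{lem:minimal}(1) with $m=n$, take $H$ and $W$ for $C$ and $V'$, and use $H\times\mathcal R_n$ and $W\times\{1,\dots,n\}$.

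By a \emph{diagonal projection} we mean the characteristic function of a clopen subset of some $X\times\{1,\dots,n\}$, regarded as an element of $M_n(A)\subseteq A\otimes\K$.
\end{rem}

\section{$C^*$-algebras of almost exact groupoids}

We start with the one consequence of exactness that will be needed. It is a form of the operator norm localization property of Chen, Tessera, Wang and Yu \cite{CTWY}, which Sako \cite{Sak} showed to be equivalent to property~A. For groups, the passage from exactness to positive definite kernels is due to Ozawa \cite{Oza}, following work of Guentner and Kaminker. We give a direct argument that works for ample groupoids.

\begin{prop}\label{prop:local}
Let $H\supseteq X$ be an exact open subgroupoid of $G$, let $C\subseteq H$ be compact, and let $\eps>0$. There is $N\in\N$ with the following property.

Let $x\in X$ and $\Omega\subseteq G_x$. Let $T$ be a self-adjoint operator on $\ell^2(\Omega)$ whose entries $T(\gamma',\gamma)$ have modulus at most $1$ and vanish unless $\gamma'\gamma^{-1}\in C$. If $\langle T\xi,\xi\rangle\ge0$ for every $\xi$ with at most $N$ non-zero coordinates, then $T\ge-\eps$.
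\end{prop}

\begin{proof}
The operator $T$ is block diagonal for the partition of $G_x$ into the sets $H_{r(\gamma)}\gamma$. After right translation we may therefore assume that $G=H$. The statement does not involve the twist, so we may also assume that $A$ is exact.

Cover $C$ by compact open bisections $B_1,\dots,B_d$, and let $u_i\in A$ be a section of modulus one over $B_i$. Fix $\eta\in(0,1)$ with $d(2\eta+4\sqrt{2\eta})\le\eps$. By exactness the representation $\lambda=\bigoplus_x\lambda_x$ is a nuclear map \cite[Theorem~3.9.1]{BO}. Together with Stinespring's theorem this gives a unital completely positive map $\varphi:A\to M_n$, a Hilbert space $\mathcal H$ and an isometry $J:\bigoplus_x\ell^2(G_x)\to\C^n\otimes\mathcal H$ such that
\[
\norm{J^*(\varphi(u_i)\otimes1)J-\lambda(u_i)}\le\eta\qquad(1\le i\le d).
\]
Fix $x$. The vectors $\zeta_\gamma=Je_\gamma$, $\gamma\in G_x$, are orthonormal. Define operators $\sigma_\gamma$ on $\mathcal H$ by $\Tr(\sigma_\gamma y)=\langle(1\otimes y)\zeta_\gamma,\zeta_\gamma\rangle$ for $y\in B(\mathcal H)$. They are positive, of trace one and of rank at most $n$. The kernel
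\[
k(\gamma,\gamma')=\Tr(\sigma_\gamma^{1/2}\sigma_{\gamma'}^{1/2})\in[0,1]
\]
is symmetric and positive semidefinite.

Suppose that $\gamma'\gamma^{-1}\in B_i$. Then $\abs{\langle(\varphi(u_i)\otimes1)\zeta_\gamma,\zeta_{\gamma'}\rangle}\ge1-\eta$. The contraction $\varphi(u_i)$ is a convex combination of unitaries, so some unitary $w\in M_n$ satisfies $\norm{(w\otimes1)\zeta_\gamma-\zeta_{\gamma'}}\le\sqrt{2\eta}$. Replacing $\zeta_\gamma$ by $(w\otimes1)\zeta_\gamma$ does not change $\sigma_\gamma$, so $\norm{\sigma_\gamma-\sigma_{\gamma'}}_1\le2\sqrt{2\eta}$. The Powers--St{\o}rmer inequality now gives
\begin{equation}\label{eq:k close}
k(\gamma,\gamma')\ge1-\sqrt{2\eta}\qquad\text{whenever }\gamma'\gamma^{-1}\in C.
\end{equation}
Next, the rank bound gives $k(\gamma,\gamma')^2\le n\Tr(\sigma_\gamma\sigma_{\gamma'})$. By orthonormality,
\begin{equation}\label{eq:k sum}
\sum_{\gamma'}k(\gamma,\gamma')^2\le n\sum_{\gamma'}\langle(1\otimes\sigma_\gamma)\zeta_{\gamma'},\zeta_{\gamma'}\rangle\le n\Tr(1\otimes\sigma_\gamma)=n^2.
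\end{equation}

Let $Q$ be the matrix with entries $k(\gamma,\gamma')^4$. By the Schur product theorem and the Schur test, $0\le Q\le n^2$. For $t>0$, let $Q_t$ be obtained from $Q$ by deleting the entries with $k(\gamma,\gamma')^2<t$. By \eqref{eq:k sum}, $Q_t$ has at most $n^2/t$ non-zero entries in each row, $\norm{Q_t}\le n^2$, and $\norm{Q-Q_t}\le tn^2$. Choose a real polynomial $p$ with $\abs{p(y)^2-y}\le\eta$ on $[0,n^2]$. Then choose $t$, depending only on $p$, $n$ and $\eta$, so that $\norm{p(Q_t)^2-p(Q)^2}\le\eta$. The real symmetric matrix $S=p(Q_t)$ has at most $N$ non-zero entries in each row, where $N$ depends only on $p$, $n$ and $t$. By \eqref{eq:k close},
\begin{equation}\label{eq:S}
\abs{S^2(\gamma',\gamma)-1}\le2\eta+4\sqrt{2\eta}\le\eps/d\qquad\text{whenever }\gamma'\gamma^{-1}\in C.
\end{equation}

Let $\xi\in\ell^2(\Omega)$ be finitely supported, and put $\xi_\beta(\gamma)=S(\beta,\gamma)\xi(\gamma)$ for $\beta\in G_x$. Each $\xi_\beta$ has at most $N$ non-zero coordinates. Hence
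\[
0\le\sum_\beta\langle T\xi_\beta,\xi_\beta\rangle=\langle T'\xi,\xi\rangle,\qquad\text{where }T'(\gamma',\gamma)=S^2(\gamma',\gamma)T(\gamma',\gamma).
\]
Every row and column of $T$ has at most $d$ non-zero entries, so $\norm{T-T'}\le\eps$ by \eqref{eq:S}.
\end{proof}

Our first goal is to compare diagonal projections. By a \emph{weight} we mean a locally constant, compactly supported function $f:G\to[0,\infty)$. Its marginals are the locally constant functions
\[
s_*f(x)=\sum_{s(g)=x}f(g),\qquad r_*f(x)=\sum_{r(g)=x}f(g).
\]
A duality argument in the spirit of Tarski's theorem (compare \cite{RS}) turns an inequality of measures into a fractional matching.

\begin{lem}\label{lem:fractional}
Let $U,V\subseteq X$ be clopen. Suppose that $V$ meets every orbit and that $\mu(U)<\mu(V)$ for all $\mu\in M(G)$. Then there are $\theta\in(0,1)$ and a weight $f$ with $s_*f=1_U$ and $r_*f\le\theta1_V$.
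\end{lem}

\begin{proof}
For clopen $Y\subseteq X$, let $\mathcal F(Y)$ be the convex set of weights $f$ supported in $r^{-1}(V)$ with $s_*f=1_Y$. It is non-empty, since $Y$ is compact and $V$ meets every orbit. Suppose that the conclusion fails. Then $r_*\mathcal F(U)$ is disjoint from the open convex set $\{h\in C(V,\mathbb R):\max h<1\}$. The Hahn--Banach theorem gives a probability measure $\nu$ on $V$ with $\int r_*f\,d\nu\ge1$ for all $f\in\mathcal F(U)$. Put
\[
m(Y)=\inf\Big\{\int r_*f\,d\nu:f\in\mathcal F(Y)\Big\}<\infty.
\]
This set function is finitely additive, because $\mathcal F(Y_1\sqcup Y_2)=\mathcal F(Y_1)+\mathcal F(Y_2)$. For a compact open bisection $B$, the map $f\mapsto f*1_B$ is a bijection $\mathcal F(r(B))\to\mathcal F(s(B))$ which preserves $r_*f$. So $m(r(B))=m(s(B))$. Finally $m(U)\ge1$, while $m(V)\le1$ because $1_V\in\mathcal F(V)$. Hence $m/m(X)$ extends to some $\mu\in M(G)$ with $\mu(U)\ge\mu(V)$, a contradiction.
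\end{proof}

In general $f$ cannot be rounded to a bisection, as that would be dynamical comparison. We can, however, remove all short cycles from its support. Cancellation along cycles is the classical way of simplifying a fractional matching; see \cite{BKS} for its use in measurable combinatorics. The additional point below is to do it continuously when there is isotropy.

Regard $C\subseteq G$ as the edge set of a bipartite multigraph on $X\sqcup X$, in which $g$ joins $s(g)$ in the first copy to $r(g)$ in the second. A \emph{circuit of length $2m$} in $C$ is a closed walk without backtracking, that is, a tuple $(g_1,h_1,\dots,g_m,h_m)\in C^{2m}$ with
\[
r(g_i)=r(h_i),\qquad s(h_i)=s(g_{i+1}),\qquad g_i\ne h_i\ne g_{i+1}\qquad(i\in\mathbb Z/m).
\]

\begin{lem}\label{lem:girth}
Let $f$ be a weight, $N\in\N$ and $\eps>0$. There is a weight $f'$ with $\supp f'\subseteq\supp f$, $r_*f'=r_*f$ and $\norm{s_*f'-s_*f}_\infty\le\eps$, whose support contains no circuit of length at most $2N$.
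\end{lem}

\begin{proof}
Shrinking the support creates no circuits. By induction it is therefore enough to remove the circuits of length $2m$, with arbitrarily small error, assuming that there are no shorter ones. Such a circuit visits no vertex twice, so its $2m$ entries are distinct. The circuits of length $2m$ form a compact set: $\supp f$ is compact, and the conditions that two arrows be distinct with equal range, or distinct with equal source, are closed because $G$ is \'etale. So these circuits are covered by finitely many boxes $B_1\times B_1'\times\dots\times B_m\times B_m'$, each made of $2m$ pairwise disjoint compact open bisections. Treating the boxes one after another, it suffices to remove the circuits in a single box, again with arbitrarily small error.

Intersect the bisections of the box with the support of the current weight $f$. Let $D=(B_m')^{-1}B_m\cdots(B_1')^{-1}B_1$, and let $\alpha:s(D)\to r(D)$ be the associated homeomorphism. For $x\in s(D)$ there is a unique walk $(g_1(x),h_1(x),\dots,g_m(x),h_m(x))$ in the box with $s(g_1(x))=x$, and it ends at $s(h_m(x))=\alpha(x)$. The maps $g_i$ and $h_i$ are homeomorphisms of $s(D)$ onto pairwise disjoint compact open sets. The circuits in the box correspond to the fixed points of $\alpha$. The function $t(x)=\min_if(g_i(x))$ takes finitely many values. For each value $c$ define decreasing clopen sets by
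\[
O_0^c=t^{-1}(c),\qquad O_{j+1}^c=O_j^c\cap\alpha(O_j^c)\cap\alpha^{-1}(O_j^c).
\]
For $n\in\N$ put $\varphi=\sum_c\frac cn\sum_{j=1}^n1_{O_j^c}$. Then $0\le\varphi\le t$, and $\varphi=t$ at every fixed point of $\alpha$.

Define $f'$ by subtracting $\varphi(x)$ from $f$ at each $g_i(x)$ and adding $\varphi(x)$ at each $h_i(x)$. This is a weight with $\supp f'\subseteq\supp f$ and $r_*f'=r_*f$, and it vanishes on some edge of every circuit in the box. In the source marginal everything cancels except at the two ends of the walks, so
\[
s_*f'-s_*f=\sum_c\frac cn\sum_{j=1}^n\big(1_{\alpha(O_j^c)}-1_{O_j^c}\big).
\]
Since $O_{j+1}^c\subseteq\alpha(O_j^c)\subseteq O_{j-1}^c$, the inner sum lies between $-1_{O_0^c}$ and $1_{O_0^c}$. The error is therefore at most $\norm f_\infty/n$.
\end{proof}

On a forest, a fractional matching with some slack gives an operator that is bounded below. The coefficients $f(1-f)$ used here also appear in Schrijver's permanent inequality \cite{Sch}.

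\begin{lem}\label{lem:forest}
Consider a finite bipartite forest with vertex classes $P$ and $Q$. Let $f$ be a positive function on its edges whose sum is $1$ at each vertex of $P$ and at most $\theta<1$ at each vertex of $Q$. Let $Z:\ell^2(P)\to\ell^2(Q)$ be a matrix with $\abs{Z(y,x)}^2=f(xy)(1-f(xy))$ if $xy$ is an edge, and $Z(y,x)=0$ otherwise. Then $Z^*Z\ge(1-\theta)^3/4$.
\end{lem}

\begin{proof}
Put $c=(1-\theta)/2$. Discard isolated vertices and root every component at a vertex of $P$. For $x\in P$, let $m(x)$ be the sum of $f$ over the edges from $x$ to its children. Then $m(x)=1$ if $x$ is a root, and $m(x)=1-f(xy)$ if $x$ has parent $y$. In both cases $m(x)\ge2c$.

Let $\xi\in\ell^2(P)$. Let $y\in Q$ have parent $x_0$ and children $x_1,\dots,x_k$, and write $f_i=f(x_iy)$. Apply the Cauchy--Schwarz inequality to $Z(y,x_0)\xi(x_0)=(Z\xi)(y)-\sum_{i\ge1}Z(y,x_i)\xi(x_i)$. This gives
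\[
f_0(1-f_0)\abs{\xi(x_0)}^2\le\Big(c+\sum_{i\ge1}f_i\Big)\Big(\frac{\abs{(Z\xi)(y)}^2}{c}+\sum_{i\ge1}m(x_i)\abs{\xi(x_i)}^2\Big).
\]
The first factor on the right is at most $c+\theta-f_0=1-c-f_0\le(1-c)(1-f_0)$. Hence
\[
\frac{f_0}{1-c}\abs{\xi(x_0)}^2\le\frac{\abs{(Z\xi)(y)}^2}{c}+\sum_{i\ge1}m(x_i)\abs{\xi(x_i)}^2.
\]
Sum over $y$ and write $I=\sum_xm(x)\abs{\xi(x)}^2$. We obtain $I/(1-c)\le\norm{Z\xi}^2/c+I$. Therefore $\norm{Z\xi}^2\ge c^2I\ge2c^3\norm\xi^2$.
\end{proof}

The following theorem needs no freeness assumption, and $M(G)$ may be empty.

\begin{thm}\label{thm:diagonal}
Suppose that $G$ is minimal and almost exact and that $X$ is infinite. Let $U,V\subseteq X$ be clopen, with $V\ne\emptyset$ and $\mu(U)<\mu(V)$ for all $\mu\in M(G)$. Then $1_U\precsim1_V$ in $A$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:minimal}(1) and the compactness of $M(G)$, there is a partition $V=V_0\sqcup V_1$ into non-empty clopen sets with $\mu(U)<\mu(V_1)$ for all $\mu$. Lemma~\ref{lem:fractional} gives $\theta_0<1$ and a weight $f_0$ with $s_*f_0=1_U$ and $r_*f_0\le\theta_01_{V_1}$. Take $H$ and $W\precsim V_0$ as in Definition~\ref{def:almost exact} for the compact set $\supp f_0$. Put $U_1=U\setminus W$, and let $f_1$ be the restriction of $f_0$ to $s^{-1}(U_1)$. Then $C=\supp f_1$ is contained in $H$. Since $1_{U\cap W}\precsim1_{V_0}$, it remains to prove that $1_{U_1}\precsim1_{V_1}$.

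Fix $\theta\in(\theta_0,1)$ and put $c=(1-\theta)^3/4$. Let $N$ be given by Proposition~\ref{prop:local} for $C^{-1}C\cup X$ and $c/2$. Apply Lemma~\ref{lem:girth} to $f_1$ and $N$ with error $1-\theta_0/\theta$, and divide the resulting weight $f'$ by $(s_*f')\circ s$ on its support. We obtain a weight $f$ with
\[
\supp f\subseteq C,\qquad s_*f=1_{U_1},\qquad r_*f\le\theta1_{V_1},
\]
whose support contains no circuit of length at most $2N$. Choose $z\in C_c(G,\Sigma)$ with $\abs z^2=f(1-f)$ pointwise. Then $z=1_{V_1}z1_{U_1}$.

Fix $x\in X$ and let $\Omega=G_x\cap r^{-1}(U_1)$. Form the bipartite graph on $\Omega\sqcup G_x$ in which $\gamma\in\Omega$ is joined to $\gamma'\in G_x$ if $f(\gamma'\gamma^{-1})>0$, and label the edge by this number. The labels sum to $1$ at each vertex of the first class and to at most $\theta$ at each vertex of the second. A cycle $\gamma_1,\gamma_1',\dots,\gamma_m,\gamma_m'$ gives the circuit $g_i=\gamma_i'\gamma_i^{-1}$, $h_i=\gamma_i'\gamma_{i+1}^{-1}$ in $\supp f$, so $m>N$. Thus the edges at any $N$ vertices of $\Omega$ form a finite forest. By Lemma~\ref{lem:forest}, $\norm{\lambda_x(z)\xi}^2\ge c\norm\xi^2$ for all $\xi\in\ell^2(\Omega)$ with at most $N$ non-zero coordinates.

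The columns of $\lambda_x(z)$ have norm at most $1$, so Proposition~\ref{prop:local} applies to $T=\lambda_x(z^*z)-c$ on $\ell^2(\Omega)$. As $x$ was arbitrary, $z^*z\ge\frac c21_{U_1}$. Taking the inverse in the corner, $v=z(z^*z)^{-1/2}$ satisfies $v^*v=1_{U_1}$ and $vv^*\le1_{V_1}$.
\end{proof}

We turn to the second half of the argument, which relates positive elements to clopen sets. For matrices, the statement we need is a form of the restricted invertibility theorem of Bourgain and Tzafriri \cite{BT}. Spielman and Srivastava \cite{SS} proved that theorem by moving a barrier while controlling a potential, and we borrow this scheme. Related paving statements for von Neumann algebras are studied in \cite{PV,OAI}; we do not use them. Our situation calls for a clopen set, an estimate in norm, and uniformity over all invariant measures. We therefore move the barrier slightly off the real axis and use a complex logarithm as the potential. Its imaginary part penalizes the spectrum that crosses the barrier.

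Below, $\log$ is the principal branch. Inverses and functional calculus of elements of a corner are taken in that corner.

\begin{lem}\label{lem:schur}
Let $B$ be a unital $C^*$-algebra with a bounded trace $\tau$. Let $b\in B$ be self-adjoint, let $p\in B$ be a projection, and put $q=1-p$. For $\im z>0$ we have
\[
\tau\big(\log(qbq-zq)\big)-\tau\big(\log(b-z)\big)=\tau\big(\log(p(b-z)^{-1}p)\big).
\]
\end{lem}

\begin{proof}
Put $R=(b-z)^{-1}$ and $Y=pRp$. The imaginary part of $Y$ is positive and invertible in $pBp$, so its spectrum lies in the open upper half-plane. The element $R'=R-RY^{-1}R$ satisfies $pR'=R'p=0$ and $q(b-z)R'=q$. Hence $R'=(qbq-zq)^{-1}$. The derivative in $z$ of the left side is $\tau(R)-\tau(R')=\tau(RY^{-1}R)$. That of the right side is $\tau(Y^{-1}pR^2p)$, which is the same. For $z=iy$ with $y\to\infty$, both sides equal $(-\log y+i\pi/2)\tau(p)+o(1)$.
\end{proof}

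For clopen $U\subseteq X$ we write $b_U=1_Ub1_U$. The point of the next proposition is that $\kappa$ can be taken arbitrarily large while $\delta$ stays fixed.

\begin{prop}\label{prop:barrier}
Suppose that $G$ is essentially free and $M(G)\neq\emptyset$. Let $b\in C_c(G,\Sigma)$ satisfy $0\le b\le1$ in $A$. Let $0<\delta<1$ and $\kappa\ge1$, and put $\Lambda=\log(1/\delta)$. Then there is a clopen $U\subseteq X$ such that, for all $\mu\in M(G)$,
\begin{equation}\label{eq:barrier}
\Lambda\,\mu(X\setminus U)+\kappa\,\tau_\mu\big((1_U-\delta^{-1}b_U)_+\big)\le\Lambda\,(1-\tau_\mu(b))+18.
\end{equation}
\end{prop}

\begin{proof}
Put $\eta=\delta/\kappa$ and $M=(1+\kappa)/\eta^2$. For $l\in[-\delta,\delta]$, $t\in[0,1]$ and clopen $U\subseteq X$ define
\begin{align*}
F_l(t)&=\re\big((1-i\kappa)\log(t-l-i\eta)\big)\\
&=\log\abs{t-l-i\eta}+\kappa\arg(t-l-i\eta),\\
P_\mu(U,l)&=\tau_\mu(F_l(b_U)),\qquad R(U,l)=(b_U-(l+i\eta)1_U)^{-1}.
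\end{align*}
Here $F_l(b_U)$ and $R(U,l)$ lie in $1_UA1_U$. Since $\eta^2\le\abs{t-l-i\eta}^2\le5$, we have
\begin{equation}\label{eq:resolvent}
\norm{R(U,l)}\le1/\eta,\qquad\im R(U,l)\ge(\eta/5)1_U.
\end{equation}
We shall move $l$ from $-\delta$ to $\delta$, shrinking $U$ so that $P_\mu$ never drops by much. None of our choices will depend on $\mu$.

\smallskip
\emph{Step 1: deleting a separated set.}
There is $\beta>0$ such that, in any unital $C^*$-algebra, elements $Y,Y'$ with norm at most $1/\eta$, imaginary part at least $\eta/5$ and $\norm{Y-Y'}\le2\beta$ satisfy $\norm{\log Y-\log Y'}\le1/(1+\kappa)$. This follows from the formula
\[
\log Y-\log Y'=\int_0^\infty(Y'+t)^{-1}(Y-Y')(Y+t)^{-1}\,dt.
\]
The functions $t\mapsto(t-l-i\eta)^{-1}$ with $\abs l\le\delta$ form a compact subset of $C[0,1]$. So they can all be approximated within $\beta$ by polynomials of degree at most some fixed $m$. Let $L=L^{-1}$ be a compact open set containing $(\supp b\cup X)^m$, and suppose that it is a union of $d$ compact open bisections. Then every $R(U,l)$ is within $\beta$ of a section supported in $L$.

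Call a clopen set $S\subseteq X$ \emph{separated} if $SLS=S$. Let $S\subseteq U$ be separated, and let $\rho$ be the function $E(R(U,l))$ on $U$. Then $\norm{1_SR(U,l)1_S-\rho1_S}\le2\beta$. By Lemma~\ref{lem:schur}, \eqref{eq:resolvent} and the choice of $\beta$,
\begin{equation}\label{eq:delete}
P_\mu(U\setminus S,l)-P_\mu(U,l)\ge\int_S\big(\log\abs\rho+\kappa\arg\rho-1\big)\,d\mu.
\end{equation}

\smallskip
\emph{Step 2: finding separated sets.}
Put $\eps_0=1/(4M)$. The compact set $s((L\cap\Iso(G))\setminus X)$ is null for every $\mu\in M(G)$. By regularity, each $\mu$ gives measure less than $\eps_0$ to some clopen neighbourhood of it, and so do all measures near $\mu$. Since $M(G)$ is compact, a finite intersection of such neighbourhoods is a clopen neighbourhood $X_0$ with $\mu(X_0)<\eps_0$ for all $\mu\in M(G)$. Every $x\notin X_0$ has a separated neighbourhood, because $(x,x)$ lies outside the compact set $(r,s)(L\setminus X)$.

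Given a clopen $B\subseteq X$, partition $B\setminus X_0$ into separated sets $D_1,\dots,D_k$. Put $S^{(0)}=\emptyset$ and $S^{(i)}=S^{(i-1)}\cup(D_i\setminus r(LS^{(i-1)}))$. Then $S=S^{(k)}$ is a separated subset of $B$ with $B\setminus X_0\subseteq r(LS)$. Consequently
\begin{equation}\label{eq:separated}
\mu(B)\le d\,\mu(S)+\eps_0\qquad(\mu\in M(G)).
\end{equation}

\smallskip
\emph{Step 3: moving the barrier.}
Choose $n$ so large that $\Delta=2\delta/n$ satisfies $M\Delta(d+2)\le1/2$. Put $l_j=-\delta+j\Delta$ and $U_0=X$. Given $U_j$ with $j<n$, consider the continuous functions
\[
\rho_j=E(R(U_j,l_{j+1})),\qquad\psi_j=\log\abs{\rho_j}+\kappa\arg\rho_j
\]
on $U_j$. Choose a clopen set $B_j$ with $\{\psi_j\ge\Lambda+2\}\subseteq B_j\subseteq\{\psi_j>\Lambda+1\}$, and a separated $S_j\subseteq B_j$ as in \eqref{eq:separated}. Put $U_{j+1}=U_j\setminus S_j$. By \eqref{eq:delete},
\begin{equation}\label{eq:gain}
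P_\mu(U_{j+1},l_{j+1})-P_\mu(U_j,l_{j+1})\ge\Lambda\,\mu(S_j).
\end{equation}
The derivative of $l\mapsto P_\mu(U_j,l)$ at $l_{j+1}$ is $-\int_{U_j}(\re\rho_j+\kappa\im\rho_j)\,d\mu$, and the second derivative is everywhere bounded by $M$ in modulus. The integrand is at most $M$ on $B_j$. Since $0<\arg\rho_j<\pi$, on $U_j\setminus B_j$ we have
\[
\re\rho_j+\kappa\im\rho_j\le\abs{\rho_j}(1+\kappa\arg\rho_j)\le e^{\psi_j}\le e^2/\delta,
\]
and this bound does not involve $\kappa$. Taylor's formula and \eqref{eq:separated} give
\begin{equation}\label{eq:loss}
P_\mu(U_j,l_{j+1})-P_\mu(U_j,l_j)\ge-\frac{e^2\Delta}{\delta}-M\Delta\big(d\,\mu(S_j)+\eps_0+\Delta\big).
\end{equation}
Put $U=U_n$. We have $\sum_j\mu(S_j)=\mu(X\setminus U)\le1$ and $n\Delta=2\delta\le2$. Adding \eqref{eq:gain} and \eqref{eq:loss} over all $j$ yields
\begin{equation}\label{eq:total}
\begin{split}
P_\mu(U,\delta)-P_\mu(X,-\delta)&\ge\Lambda\,\mu(X\setminus U)-2e^2-M(\Delta d+2\eps_0+2\Delta)\\
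&\ge\Lambda\,\mu(X\setminus U)-16.
\end{split}
\end{equation}

\smallskip
\emph{Step 4: the endpoints.}
Let $t\in[0,1]$. We have $\arg(t+\delta-i\eta)\ge-\eta/\delta=-1/\kappa$. By concavity of the logarithm,
\[
F_{-\delta}(t)\ge\log(t+\delta)-1\ge-\Lambda(1-t)-1.
\]
On the other hand, $\arg(t-\delta-i\eta)$ is negative, and it is at most $-\pi/2$ when $t\le\delta$. As $\log\sqrt5<1$, this gives
\[
F_\delta(t)\le1-\kappa(1-t/\delta)_+.
\]
Substituting these two estimates in \eqref{eq:total} proves \eqref{eq:barrier}.
\end{proof}

Proposition~\ref{prop:barrier} leaves an arbitrarily small amount of spectrum below the barrier. Exactness lets us remove it.

\begin{thm}\label{thm:RI}
For every $\eps>0$ there is $\delta_0\in(0,1)$, depending only on $\eps$, with the following property. Suppose that $G$ is minimal, essentially free and almost exact, that $X$ is infinite, and that $M(G)\neq\emptyset$. Then for every $b\in A$ with $0\le b\le1$ there is a clopen $U\subseteq X$ such that
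\[
1_Ub1_U\ge\delta_01_U\qquad\text{and}\qquad\mu(U)\ge\tau_\mu(b)-\eps\quad\text{for all }\mu\in M(G).
\]
\end{thm}

\begin{proof}
Choose $0<\delta<\min(\eps,1)$ such that $\Lambda=\log(1/\delta)$ satisfies $18/\Lambda<\eps/4$, and put $\delta_0=\delta/8$. Take $c\in C_c(G,\Sigma)$ with $0\le c\le1$ and $\norm{b-c}<\delta/8$. By almost exactness and Lemma~\ref{lem:minimal}(1), there are an exact open subgroupoid $H\supseteq X$ and a clopen set $W$, with $\mu(W)<\eps/4$ for all $\mu$, such that the compact set
\[
C=X\cup\big((\supp c)\setminus s^{-1}(W)\big)
\]
is contained in $H$. Let $N$ be given by Proposition~\ref{prop:local} for $C$ and $\delta/4$. Only now do we choose $\kappa\ge1$, so large that $4N(\Lambda+18)/\kappa<\eps/4$.

Let $U_0$ be the set given by Proposition~\ref{prop:barrier} for $c$, $\delta$ and $\kappa$, and put $h=(1_{U_0}-\delta^{-1}c_{U_0})_+$. For every $\mu\in M(G)$ we have
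\[
\mu(U_0)\ge\tau_\mu(c)-\eps/4,\qquad\tau_\mu(h)\le(\Lambda+18)/\kappa.
\]
Choose a clopen set $Y$ with $\{E(h)\ge\frac1{2N}\}\subseteq Y\subseteq\{E(h)>\frac1{4N}\}$. Then $\mu(Y)\le4N\tau_\mu(h)<\eps/4$. So $U=U_0\setminus(Y\cup W)$ satisfies $\mu(U)\ge\tau_\mu(b)-\eps$.

Fix $x\in X$ and put $\Omega=G_x\cap r^{-1}(U)$. Let $\xi\in\ell^2(\Omega)$ be a unit vector with at most $N$ non-zero coordinates. The norm of a positive matrix is at most its trace, so
\[
\langle\lambda_x(h)\xi,\xi\rangle\le\sum_{\gamma\in\supp\xi}E(h)(r(\gamma))\le\frac12.
\]
Since $h\ge1_{U_0}-\delta^{-1}c_{U_0}$, it follows that $\langle\lambda_x(c)\xi,\xi\rangle\ge\delta/2$. The section $c_U$ is supported in $C$, so Proposition~\ref{prop:local} applies to $\lambda_x(c_U)-\delta/2$ on $\ell^2(\Omega)$. As $x$ was arbitrary, $c_U\ge\frac\delta41_U$. Hence $b_U\ge\frac\delta81_U$.
\end{proof}

Applying this theorem to an element and to its complement traps every Cuntz class between diagonal projections.

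\begin{lem}\label{lem:sandwich}
Let $G$ be as in Theorem~\ref{thm:RI}, let $a\in(A\otimes\K)_+$ and let $\eps>0$. There is a continuous function $g:M(G)\to[0,\infty)$ with
\[
d_\mu((a-\eps)_+)\le g(\mu)\le d_\mu(a)
\]
and with the following property. For every $\eta>0$ there are diagonal projections $p,q$ such that $p\precsim a$, $(a-\eps)_+\precsim q$, and
\[
\tau_\mu(p)\ge g(\mu)-\eta,\qquad\tau_\mu(q)\le g(\mu)+\eta\qquad(\mu\in M(G)).
\]
\end{lem}

\begin{proof}
Choose $n$ and $a_0\in M_n(A)_+$ with $\norm{a-a_0}<\eps/3$. Put $a_1=(a_0-\eps/3)_+$, $y=(a_1-\eps/3)_+$ and $e=\min(3a_1/\eps,1)$. Then $e\precsim a$, $(a-\eps)_+\precsim y$ and $ey=y$. So $g(\mu)=\tau_\mu(e)$ satisfies the first assertion.

By Remark~\ref{rem:amplify} we may apply Theorem~\ref{thm:RI} in $M_n(A)$, with tolerance $\eta/n$, to $e$ and to $1-e$. We get diagonal projections $p,p'\in M_n(A)$ with
\begin{align*}
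pep&\ge\delta_0p,&\tau_\mu(p)&\ge g(\mu)-\eta,\\
p'(1-e)p'&\ge\delta_0p',&\tau_\mu(p')&\ge n-g(\mu)-\eta.
\end{align*}
Thus $p\precsim e\precsim a$. Put $q=1-p'$, so that $\tau_\mu(q)\le g(\mu)+\eta$. We have $\norm{e^{1/2}p'e^{1/2}}=\norm{p'ep'}\le1-\delta_0$ and $e^{1/2}y=y$. Hence $yp'y\le(1-\delta_0)y^2$, that is, $yqy\ge\delta_0y^2$. Therefore $y\precsim q$.
\end{proof}

All the ingredients of the main theorem are now in place.

\begin{proof}[Proof of Theorem~\ref{thmA}]
The algebra $A$ is infinite-dimensional, and it is simple by Lemma~\ref{lem:minimal}(3).

Suppose first that $M(G)=\emptyset$. For non-zero $b\in A_+$, Lemma~\ref{lem:minimal}(3) and Theorem~\ref{thm:diagonal} give a non-empty clopen $U$ with $1\precsim1_U\precsim b$. So $A$ is purely infinite. It then has real rank zero \cite{Zha}, and $\Cu(A)=\{0,\infty\}$ is almost unperforated and almost divisible. The simple infinite algebra $A\otimes\Z$ is purely infinite as well \cite{GJS}, so it has the same Cuntz semigroup.

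From now on $M(G)\ne\emptyset$. The traces $\tau_\mu$ are faithful, so $A$ is stably finite.

\smallskip
\emph{Strict comparison.} We prove it with respect to the traces $\tau_\mu$ alone. Let $a,b\in(A\otimes\K)_+$ satisfy $d_\mu(a)<d_\mu(b)$ for all $\mu\in M(G)$, and let $\eps>0$. Take $g$ from Lemma~\ref{lem:sandwich} for $a$ and $\eps$. The open sets $\{\mu:g(\mu)<d_\mu((b-\eps')_+)\}$ increase as $\eps'\to0$ and cover $M(G)$, so one of them equals $M(G)$. Let $g'$ be the function given by Lemma~\ref{lem:sandwich} for $b$ and this $\eps'$. Then $g<g'$, and so $g+2\eta<g'$ for some $\eta>0$. The lemma provides diagonal projections $q$ and $p$ with $(a-\eps)_+\precsim q$, $p\precsim b$ and
\[
\tau_\mu(q)\le g(\mu)+\eta<g'(\mu)-\eta\le\tau_\mu(p)\qquad(\mu\in M(G)).
\]
Theorem~\ref{thm:diagonal}, applied to $G\times\mathcal R_n$ for large $n$, gives $q\precsim p$. Thus $(a-\eps)_+\precsim b$ for every $\eps>0$, and $a\precsim b$. In particular, $\Cu(A)$ is almost unperforated.

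\smallskip
\emph{Almost divisibility.} Let $a$, $\eps$ and $k$ be given. We may assume $(a-\eps)_+\ne0$. Then the function $g$ of Lemma~\ref{lem:sandwich} is strictly positive. Choose $\eta>0$ with $(3k+3)\eta<\min g$, and a diagonal projection $p\precsim a$ with $\tau_\mu(p)\ge g(\mu)-\eta$. Lemma~\ref{lem:minimal}(2), applied to some $G\times\mathcal R_n$, gives a diagonal projection $p_0$ with
\[
(3k+1)\tau_\mu(p_0)\le\tau_\mu(p)\le(3k+2)\tau_\mu(p_0)\qquad(\mu\in M(G)).
\]
It follows that $3k\,\tau_\mu(p_0)<d_\mu(a)$ and
\[
3(k+1)\tau_\mu(p_0)\ge\frac{3k+3}{3k+2}\,(g(\mu)-\eta)>g(\mu)\ge d_\mu((a-\eps)_+).
\]
By the previous paragraph, $y=3\langle p_0\rangle$ satisfies $ky\le\langle a\rangle$ and $\langle(a-\eps)_+\rangle\le(k+1)y$. So $A$ is pure. It has stable rank one by Theorem~\ref{thm:quoted}(1), and Theorem~\ref{thm:quoted}(3) gives the assertion about $\Cu(A\otimes\Z)$.

\smallskip
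\emph{Real rank zero.} We claim that for every $a\in(A\otimes\K)_+$ and $\eps>0$ there is a projection $q$ with $(a-\eps)_+\precsim q\precsim a$. If the spectrum of $a$ misses $(0,\eps/2)$, take the support projection of $a$. Otherwise there is a continuous function $0\le f\le1$ supported in $(0,\eps/2)$ with $f(a)\ne0$. By faithfulness and compactness, there is $\eta>0$ with $\tau_\mu(f(a))\ge2\eta$ for all $\mu$. Hence $d_\mu(a)\ge d_\mu((a-\eps/2)_+)+2\eta$. Lemma~\ref{lem:sandwich}, applied to $(a-\eps/2)_+$ and $\eps/2$, gives a projection $q$ with $(a-\eps)_+\precsim q$ and
\[
\tau_\mu(q)\le d_\mu((a-\eps/2)_+)+\eta<d_\mu(a).
\]
So $q\precsim a$ by strict comparison, which proves the claim.

A projection $q\precsim a$ satisfies $q\precsim(a-\eps')_+$ for all small $\eps'>0$. Using the claim repeatedly, we therefore obtain an increasing sequence of classes of projections with supremum $\langle a\rangle$. By Theorem~\ref{thm:quoted}(2), $A$ has real rank zero.
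\end{proof}

\begin{proof}[Proof of Corollaries~\ref{corB} and~\ref{corC}]
In Corollary~\ref{corB} the transformation groupoid is minimal and exact. In case (1) it is essentially free and has an invariant measure, so it is effective. In case (2) it is effective, and essential freeness is vacuous. In Corollary~\ref{corC}, Kumjian's theorem \cite{Kum} writes $A$ as $C_r^*(G,\Sigma)$ for a twist over a principal Hausdorff \'etale groupoid whose unit space is the spectrum of the diagonal. This groupoid is ample and exact, and it is minimal because $A$ is simple. Theorem~\ref{thmA} applies in all cases.
\end{proof}

\begin{rem}
For exact groupoids, the comparison statement does not need minimality. Suppose that $G$ is exact and essentially free, and that every non-empty closed invariant subset of $X$ carries an invariant probability measure. Then a clopen set $V$ with $\mu(V)>0$ for all $\mu\in M(G)$ meets every orbit. The proofs of Theorems~\ref{thm:diagonal} and~\ref{thm:RI} go through with $H=G$ and $W=V_0=\emptyset$, and Lemma~\ref{lem:sandwich} and the proof of strict comparison are unchanged. Thus $a\precsim b$ whenever $d_\mu(a)<d_\mu(b)$ for all $\mu\in M(G)$. The case of the uniform Roe algebra of a countable amenable group is due to Elliott, Li, Niu and Zhang \cite{ELNZ}.
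\end{rem}

\begin{rem}
The isomorphism $\Cu(A)\cong\Cu(A\otimes\Z)$ in Theorem~\ref{thmA} cannot be improved to $\Z$-stability. The translation action of $\mathrm{SL}_3(\mathbb Z)$ on $\mathrm{SL}_3(\mathbb Z_p)$ falls under Corollary~\ref{corB}(1). The group is not inner amenable and the action is strongly ergodic, so the associated $\mathrm{II}_1$ factor is full \cite{Cho}, and the crossed product is not $\Z$-stable. We do not know whether almost exactness can be omitted from Theorem~\ref{thmA}.
\end{rem}

\end{document}
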